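# Conformal blocks as Borel sums of the CIV-DV genus expansion

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The multi-Penner β-ensemble has two expansions: the quasiclassical Dijkgraaf–Vafa series in $\hbar$ and the Dotsenko–Fateev series in the moduli $q$. Morozov and Shakirov checked that their lowest terms agree for the 3-Penner potential. We turn this agreement into an identity between functions, for every $\beta>0$ and any number of punctures. At small but finite $q$, the CIV-DV prepotentials of all genera converge on a common domain and grow at most factorially. For real couplings and filling fractions the genus expansion is Borel summable along the imaginary axis, and its Borel sum is exactly the logarithm of the multi-point Virasoro block. The expansion is also asymptotic to this logarithm for real $\hbar$, outside exponentially small neighbourhoods of the Kac poles. The main step is to show that the block has no zeros in a polydisc independent of $\hbar$.

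## 1 Introduction

The matrix-model form of the AGT relation [1, 2] represents Virasoro blocks on the sphere by Dotsenko–Fateev integrals [3, 4]

$$
Z=\prod_{i<j}(x_j-x_i)^{\frac{\alpha_i\alpha_j}{2\beta\hbar^2}}\int d^Nz\prod_{m<m'}|z_m-z_{m'}|^{2\beta}\,e^{-\frac1\hbar\sum_mV(z_m)},\qquad V(z)=-\sum_{i=1}^{r+1}\alpha_i\log|z-x_i|. \tag{1}
$$

Here $\beta>0$, $r\ge2$ and $0=x_1<x_2<\dots<x_{r+1}=1$. The moduli are $q_k=x_{k+1}/x_{k+2}$ for $1\le k\le r-1$. We write $\|q\|=\max|q_k|$ and $t=1/\hbar$. There are two ways to distribute the eigenvalues among groups of sizes $N_1,\dots,N_r$.

**1)** In the **quasiclassical method** [5], one takes $\alpha_i>0$, places $N_a$ eigenvalues at the critical point of $V$ in $(x_a,x_{a+1})$, and expands in Gaussian correlators. This gives a formal series $Z^{(DV)}$. After removing the leading power $\Omega$ of the moduli and putting $S_a=\hbar N_a$, one obtains the genus expansion

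$$
\log\frac{Z^{(DV)}}{\Omega}-\Big(\log\frac{Z^{(DV)}}{\Omega}\Big)_{q=0}=\sum_{h\ge0}\hbar^{h-2}F_{h/2}(S,q). \tag{2}
$$

The $F_g$ are the β-deformed CIV-DV prepotentials, normalized to vanish at $q=0$. The subtracted term is the Stirling expansion of an explicit product of Gamma functions.

**2)** In the **contour method** [4, 6], one integrates $N_a$ eigenvalues over $[0,x_{a+1}]$ and expands in $q$ under the integral sign. The result $Z^{(CFT)}$ is a product of $\Omega$, Selberg integrals and the comb-channel Virasoro block $\mathcal B(q)=1+\dots$. The central charge is $13-6\beta-6/\beta$, and the dimensions are $\Delta(p)=\big(p^2-(1-\beta)^2\big)/4\beta$ with momenta

$$
p_i=\alpha_it+1-\beta,\qquad P_k=A_kt+1-\beta,\qquad A_k=\sum_{i\le k+1}\alpha_i+2\beta\sum_{a\le k}S_a. \tag{3}
$$

The momentum $p_i$ sits at $x_i$, and $P_0=p_1$. The momenta $P_1,\dots,P_{r-1}$ are internal, and $P_r$ sits at infinity. The coefficients of $\mathcal B$ can have poles at the *Kac points*

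$$
\tau=\frac{\pm(m-\beta m')-1+\beta}{A_k},\qquad m,m'\ge1,\quad 1\le k\le r-1. \tag{4}
$$

We call $mm'$ the level of $\tau$. We call $t$ *non-resonant* if $|t-\tau|\ge e^{-\max(m,m')}$ for every Kac point.

**1) vs. 2)** Morozov and Shakirov [7] compared six coefficients of the two expansions for $r=2$ and conjectured that $Z^{(CFT)}=Z^{(DV)}$. As an equality of formal series, this follows from Laplace's method (section 3). It leaves open whether the genus expansion determines the block at finite $\hbar$ and $q$. We show that it does.

**Theorem.** *The equality $Z^{(CFT)}=Z^{(DV)}$ holds to all orders. Each $q$-coefficient of $F_g$ is the Taylor series at $S=0$ of a polynomial in $\alpha_i,S_a,A_1^{-1},\dots,A_{r-1}^{-1}$, with which we identify it.*

*Let $\alpha_i,S_a$ be complex, with $|\alpha_i|,|S_a|\le K$ and $|A_k|\ge1/K$ for $1\le k\le r-1$. There are positive constants $\rho_0,C,T_0$, depending only on $\beta,r,K$, such that the following holds for $\|q\|<\rho_0$.*

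*(a) The $q$-series of every $F_g$ converges, and $|F_g|\le C^{2g+1}(2g)!$.*

*Suppose in addition that $A_1,\dots,A_{r-1}$ are real.*

*(b) The Borel transform $\widehat F(\xi)=\sum_{h\ge1}F_{h/2}\,\xi^{h-1}/(h-1)!$ extends holomorphically to the strip $|\mathrm{Re}\,\xi|<C^{-1}\log(\rho_0/\|q\|)$, where $|\widehat F(\xi)|\le e^{|\mathrm{Im}\,\xi|}$. For $\pm\,\mathrm{Im}(1/\hbar)>1$ the block converges, has no zeros, and satisfies*

$$
\boxed{\ \hbar^2\log\mathcal B=F_0+\int_0^{\mp i\infty}e^{-\xi/\hbar}\,\widehat F(\xi)\,d\xi\ } \tag{5}
$$

*(c) For every non-resonant $t=1/\hbar$ with $|t|\ge T_0$, real or complex, the block converges and has no zeros. For all $H\ge0$,*

$$
\Big|\hbar^2\log\mathcal B-\sum_{h<H}\hbar^hF_{h/2}\Big|\le C^{H+1}H!\,|\hbar|^H. \tag{6}
$$

*The resonant real $t$ with $|t|\ge T$ have total length at most $Ce^{-T/C}$.*

Earlier work falls into three groups.

- Convergence of Nekrasov series at fixed parameters was studied in [8, 9, 10]. Le Floch [10] treats general unitary quivers for non-real $\beta$, and SQCD, which includes $r=2$, also for $\beta>0$. These results do not control zeros as $\hbar\to0$.
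- Exponentiation in the different limit of large central charge is known coefficient by coefficient [11], and analytically for the one-point torus block [12]. Convergence of classical blocks is studied in [13].
- Multi-cut β-ensembles have all-order asymptotic expansions [14], and the unrefined topological recursion obeys factorial bounds [15]. Borel summability is proved for the resolved conifold [16] and for genus-zero curves attached to the Painlevé equations [17]. A conjectural resurgent structure of refined free energies is given in [18], and the unrefined gauge theories are studied in [19].

The closest precedent for (5) is [16], where the Gopakumar–Vafa series appears as a limit of Borel sums along rays approaching the imaginary axis. To our knowledge, (5) has not been proved before, even for $r=2$.

Section 2 shows the mechanism in an elementary example. Section 3 proves the formal equality. Section 4 excludes zeros of the block for non-real momenta, and section 5 extends this up to the real axis. Section 6 sums the genus expansion. The Appendix contains a uniform bound on Nekrasov sums. In the proofs, $C$ and $c$ are positive constants that may change from line to line. They depend only on $\beta$, $r$ and, in sections 5 and 6, on $K$.

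## 2 A toy model: a sum over poles

Let $0<q<1$ and consider

$$
f(t)=\sum_{n\ge1}\frac{q^n}{t-n}\ \sim\ \sum_{h\ge0}t^{-h-1}\sum_{n\ge1}n^hq^n .
$$

Each term of the $q$-series has a convergent expansion in $1/t$, but the total expansion diverges factorially. Its Borel transform is

$$
\sum_{n\ge1}q^ne^{n\xi}=\frac{qe^\xi}{1-qe^\xi}.
$$

This function has poles at $\log(1/q)+2\pi i\mathbb Z$ and is bounded on the imaginary axis. Its Laplace integral along that axis returns $f(t)$ for non-real $t$.

Two properties of the coefficient of $q^n$ are responsible. Its poles lie on a real segment of length $O(n)$, and it is at most $C^n$ at unit distance from that segment. For $\hbar^2\log\mathcal B$ the first property comes from the Kac determinant. The second requires a zero-free region for $\mathcal B$ that does not shrink as $t\to\infty$, even along the lines $\mathrm{Im}\,t=\pm1$. Sections 4 and 5 provide this region.

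## 3 $\hbar$-expansion at fixed filling numbers

Let $V_i(x)$ be the normalized primary vertex operator of dimension $\Delta_i=\Delta(p_i)$ between Verma modules. The block is defined by

$$
\langle P_r|V_{r+1}(1)V_r(x_r)\cdots V_2(x_2)|P_0\rangle=\Omega\,\mathcal B(q),\qquad \Omega=\prod_{i=2}^rx_i^{\gamma_i}, \tag{7}
$$

where $\gamma_i=\Delta(P_{i-1})-\Delta(P_{i-2})-\Delta_i$.

In this section $\alpha_i>0$, the $N_a$ are fixed non-negative integers, and $t\to+\infty$. Put $z=x_{a+1}v$ for the eigenvalues of the $a$-th group. The integrand of (1) becomes $\Omega\,w(v)E(v,q)\,d^Nv$. Here $w$ is the product over the groups of the Selberg weights

$$
\prod_{m<m'}|v_m-v_{m'}|^{2\beta}\prod_m v_m^{(\alpha_1+\dots+\alpha_a)t+2\beta(N_1+\dots+N_{a-1})}(1-v_m)^{\alpha_{a+1}t}.
$$

The factor $E$ is a product of powers of expressions $1-(\text{inner position})/(\text{outer position})$. Hence $E=\sum_{\mathbf n}E_{\mathbf n}q^{\mathbf n}$, where $E_{\mathbf 0}=1$ and each $E_{\mathbf n}$ is a Laurent polynomial in $v$ and a polynomial in $t$. The contour method gives

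$$
Z^{(CFT)}=\Omega\sum_{\mathbf n}q^{\mathbf n}\int_{[0,1]^N}wE_{\mathbf n}\,d^Nv=\Omega\,\mathcal B(q)\int_{[0,1]^N}w\,d^Nv. \tag{8}
$$

Each integral converges for large $t$.

The second equality in (8) is the screening construction [3, 4, 20], which we recall. Multiply the free-field exponential at $x_{a+1}$ by $N_a$ screening currents integrated over $[0,x_{a+1}]$. The commutator of a screening current with $L_n$ is a total derivative. Between states of bounded level, the boundary terms vanish for large $t$. The product therefore obeys the commutation relations of $V_{a+1}$. For large $t$, the Fock modules coincide with Verma modules up to any given level, so the product is a multiple of $V_{a+1}$. Wick's theorem then gives (8).

**Proposition 1.** *The large-$t$ expansion of each $q$-coefficient of $Z^{(CFT)}/\Omega$ equals the corresponding $q$-coefficient of $Z^{(DV)}/\Omega$.*

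*Proof.* At $q=0$, the rescaled potential of the $a$-th group has a non-degenerate minimum at
$$v_a=\frac{\alpha_1+\dots+\alpha_a}{\alpha_1+\dots+\alpha_{a+1}}.$$
For small $q$ it has a minimum $v_a(q)$ analytic in $q$. Choose a smooth cutoff $\chi$, compactly supported in $(0,1)^N$ and equal to $1$ near the point where every eigenvalue is at its minimum. Put $J(q,t)=\int\chi wE\,d^Nv$ for small real $q$.

Substitute $v=v_a(q)+\eta/\sqrt t$. All eigenvalues of a group are shifted by the same amount, so the non-smooth factors $|\eta_m-\eta_{m'}|^{2\beta}$ do not depend on $q$. Extract the classical exponential and the overall power of $t$. The other factors are smooth in $(q,t^{-1/2})$. By strict convexity of the potential, they and all their derivatives are dominated by a Gaussian in $\eta$ times a polynomial.

Laplace's expansion of $J$ therefore holds together with all its $q$-derivatives. By definition this expansion is $Z^{(DV)}/\Omega$. On the other hand, the Taylor coefficients of $J$ at $q=0$ are $\int\chi wE_{\mathbf n}$. They differ from the integrals in (8) by terms that are exponentially small relative to $\int w$. ∎

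## 4 $q$-expansion for complex momenta

Write $\log\mathcal B=\sum_{n\ge1}W_n$, with $W_n$ homogeneous of degree $n$ in $q$. In this section the momenta are arbitrary complex numbers subject to

$$
|p_i|\le R,\quad|P_k|\le R\ \ (0\le k\le r),\qquad |\mathrm{Im}\,P_k|\ge dR\ \ (1\le k\le r-1), \tag{9}
$$

where $R\ge1$ and $0<d\le1$. We use the following upper bound, proved in the Appendix.

**Proposition 2.** *Under (9), $\mathcal B$ converges for $\|q\|\le cd^2$, and there $|\mathcal B|\le e^{CR^2}$.*

Our aim is the corresponding bound for the logarithm.

**Proposition 3.** *Under (9), $|W_n|\le R^2\big(C\|q\|/d^4\big)^n$ for all $n\ge1$.*

We argue by induction on $r$, starting from $\mathcal B=1$ for $r=1$. We insert a degenerate field in the last tube, express a product of two blocks through a Wronskian, and estimate the Wronskian by a Riccati recursion. For classical blocks, such recursions are a familiar way to compute accessory parameters [21].

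### 4.1 The degenerate field

Put $P=P_{r-1}$, $\Delta=\Delta(P)$ and $q'=(q_1,\dots,q_{r-2})$. Write
$$V_r(x_r)\cdots V_2(x_2)|P_0\rangle=\Omega\,|\Xi\rangle.$$
The coefficient of $q_{r-1}^n$ in $|\Xi\rangle$ has level $n$. The level-zero part is $\mathcal B'(q')|P\rangle$, where $\mathcal B'$ is the block with one puncture fewer.

Let $\psi(x)$ be the level-two degenerate field of dimension $\Delta_\psi=\frac{3\beta}4-\frac12$. Put $p_\infty=P_r+\beta$ and $\Delta_\infty=\Delta(p_\infty)$. The two fusion channels $P\to P\pm\beta$ give

$$
\Psi^\pm=\langle p_\infty|V_{r+1}(1)\psi(x)|\Xi\rangle,\qquad f^\pm=\langle p_\infty|V_{r+1}(1)\psi(x)|P\rangle=x^{\nu_\pm}(1+O(x)),
$$

where $\nu_\pm=(1-\beta\pm P)/2$. The functions $\Omega\Psi^\pm$ are annihilated by the BPZ operator [22]

$$
-\frac1\beta\partial_x^2-\Big(\frac1x+\frac1{x-1}\Big)\partial_x+\sum_{i=1}^{r+1}\frac{\Delta_i}{(x-x_i)^2}+\frac{\Delta_*}{x(x-1)}+\sum_{i=2}^r\frac{x_i(x_i-1)}{x(x-1)(x-x_i)}\partial_{x_i}, \tag{10}
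$$

with $\Delta_*=\Delta_\infty-\Delta_\psi-\sum_{i=1}^{r+1}\Delta_i$. The functions $f^\pm$ satisfy the same equation with only two finite punctures, of dimensions $\Delta$ at $0$ and $\Delta_{r+1}$ at $1$.

Put $y=q_{r-1}/x$ and $\vartheta=x\partial_x$, the derivative being taken at fixed $q$. The Ward identity reads, for $k\ge1$ and a vector $v$ of level $|v|$,

$$
\langle L_{-k}v\rangle=\Big[(1-x^{-k})\vartheta+(k-1)\Delta_\psi x^{-k}+k\Delta_{r+1}+\Delta+|v|+\Delta_\psi-\Delta_\infty\Big]\langle v\rangle, \tag{11}
$$

where $\langle v\rangle=\langle p_\infty|V_{r+1}(1)\psi(x)|v\rangle$. A vector of level $n$ thus contributes at most $n$ powers of $1/x$. Consequently

$$
\Psi^\pm=x^{\nu_\pm}\exp\big(\sigma_0+s^\pm\big),\qquad \sigma_0=\log\mathcal B'(q'),
$$

where $s^\pm$ is a power series in $x,y,q'$ that vanishes at $x=y=0$.

### 4.2 The Wronskian identity

For a series in $x,y,q'$, let $[\,\cdot\,]_0$ denote the sum of its terms with equal powers of $x$ and $y$. Since $xy=q_{r-1}$, this is a series in $q$. Let $\mathcal B_\pm$ be the blocks (7) with momentum $p_\infty\mp\beta$ at infinity. In particular $\mathcal B_+=\mathcal B$.

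**Lemma 4.** *As formal series,*

$$
\boxed{\ \log(\mathcal B_+\mathcal B_-)=2\sigma_0+\Big[s^++s^-+\log\Big(1+\frac{\vartheta s^+-\vartheta s^-}{P}\Big)\Big]_0\ } \tag{12}
$$

*Proof.* Let $\mathcal D=(1-1/x)\vartheta$. This operator maps $\mathbb C[1/x]$ into $x^{-1}\mathbb C[1/x]$. Multiplying the equation for $f^\pm$ by $(x-1)^2$ puts it in the form
$$\mathcal D^2f=c_1\mathcal Df+c_0f,\qquad c_0,c_1\in\mathbb C[1/x].$$
At $x=\infty$, the roots of $\lambda^2=c_1\lambda+c_0$ are $\lambda_\pm=(1-2\beta\pm p_\infty)/2$.

Since $(1-x^{-k})\vartheta=(1+x^{-1}+\dots+x^{1-k})\mathcal D$, the operators in (11) are polynomials in $1/x$ and $\mathcal D$. Hence

$$
\Psi^\pm=G_1f^\pm+G_2\mathcal Df^\pm,\qquad G_1,G_2\in\mathbb C[1/x][[q]],
$$

with the same $G_1,G_2$ for both signs. Apply $\mathcal D$ and take the determinant. The ratio of Wronskians is

$$
G:=\frac{\mathrm{Wr}(\Psi^+,\Psi^-)}{\mathrm{Wr}(f^+,f^-)}=G_1(G_1+\mathcal DG_2+c_1G_2)-G_2(\mathcal DG_1+c_0G_2).
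$$

It belongs to $\mathbb C[1/x][[q]]$. At $x=\infty$ it equals $(G_1+\lambda_+G_2)(G_1+\lambda_-G_2)$.

The value of $G_1+\lambda_\pm G_2$ at infinity is obtained by substituting $1/x\to0$ and $\mathcal D\to\lambda_\pm$ in (11). We have
$$\Delta_\infty-\Delta_\psi-\lambda_\pm=\Delta(p_\infty\mp\beta).$$
After the substitution, (11) is therefore the Ward identity for $\langle p_\infty\mp\beta|V_{r+1}(1)|v\rangle$. So $G|_{x=\infty}=\mathcal B_+\mathcal B_-$.

The $q$-coefficients of $\log G$ are polynomials in $1/x$, so their values at infinity are their constant terms in $x$. Finally,

$$
\Psi^-\vartheta\Psi^+-\Psi^+\vartheta\Psi^-=Px^{1-\beta}e^{2\sigma_0+s^++s^-}\Big(1+\frac{\vartheta s^+-\vartheta s^-}{P}\Big).
$$

The same expression for $f^\pm$ is $Px^{1-\beta}(1+O(x))$ and does not depend on $q$. Taking the logarithm of the ratio and then the constant term in $x$ gives (12). ∎

### 4.3 The Riccati recursion

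Introduce

$$
X=\frac x{1-x},\qquad Y_i=\frac{y\zeta_i}{1-y\zeta_i},\qquad \zeta_i=\frac{x_i}{x_r},\qquad D_k=q_k\partial_{q_k},\qquad D=D_{r-1}.
$$

Each $\zeta_i$ is a monomial in $q'$. On $x^my^n$, the operators $\vartheta$ and $D$ act as multiplication by $j=m-n$ and by $n$.

Multiply (10) by $-\beta x^2$. The last sum becomes $-\beta\sum_i(1+X+Y_i)\,x_i\partial_{x_i}$, where $x_i\partial_{x_i}=D_{i-1}-D_{i-2}$ and $D_0=0$. For $s=s^\pm$ we obtain

$$
(\vartheta^2\pm P\vartheta-\beta D)s=-(\vartheta s)^2+\beta X\vartheta s+\beta(X+Y_r)Ds+\beta\sum_{k=1}^{r-2}(Y_{k+1}-Y_{k+2})D_k(s+\sigma_0)+\beta u, \tag{13}
$$

$$
u=(\nu_\pm-\Delta_*)X+\Delta_{r+1}X^2+\sum_{i=2}^r\big[\Delta_i(2Y_i+Y_i^2)+\gamma_i(X+Y_i)\big].
$$

We solve (13) modulo $y^{M+1}$, with $M=\lfloor R^2\rfloor$.

The left side multiplies $x^my^n$ by $e_{jn}=j^2\pm Pj-\beta n$. Taking imaginary parts gives $|e_{jn}|\ge dR|j|$. If $|j|\le R$, then $\beta n\le|e_{jn}|+2R|j|$. If $|j|>R$ and $n\le M$, then $n\le R|j|$. In both cases

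$$
R|j|+n\le \frac Cd\,|e_{jn}|\qquad(n\le M). \tag{14}
$$

The derivatives $D_k$ are handled by binomial weights, as in the Cauchy–Kovalevskaya theorem. For $g=\sum g_{mn\mathbf l}\,x^my^nq'^{\,\mathbf l}$ with $n\le M$, and for $\rho,\rho_1\le\frac12$, put

$$
\|g\|=\sum|g_{mn\mathbf l}|\,\rho^{m+n}\rho_1^{|\mathbf l|}\binom{m+n+|\mathbf l|}{|\mathbf l|}^{-1}.
$$

Vandermonde's identity shows that this norm is submultiplicative. It dominates the supremum over $|x|,|y|\le\rho/2$, $\|q'\|\le\rho_1/2$. Let $\|g\|_*$ be the same sum with the extra weight $R|j|+n$.

For $s$ vanishing at $x=y=0$ we have

$$
\|s\|\le\|s\|_*,\qquad\|Ds\|\le\|s\|_*,\qquad\|\vartheta s\|\le\frac{\|s\|_*}R,\qquad\|yD_ks\|\le4\rho\|s\|_*.
$$

For the last inequality, note that $yD_k$ multiplies the contribution of a monomial by
$$\frac{l_k\,\rho\,(m+n+1)}{m+n+|\mathbf l|+1}\le\rho(m+n+1)\le4\rho(R|j|+n).$$

We also have $\|X\|\le2\rho$, $\|Y_i/y\|\le2$ and $\|u\|\le C\rho R^2$. By the induction hypothesis we can choose $\rho_1=cd^4$ so that $\|\sigma_0\|\le R^2$ and $\|D_k\sigma_0\|\le R^2$.

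Let $\mathcal E_h$ be the $*$-norm of the part of $s$ with $m+n\le h$, so that $\mathcal E_0=0$. In degree $h+1$, the right side of (13) involves only terms of $s$ of degree at most $h$. Thus (14) gives

$$
\mathcal E_{h+1}\le\frac {C'}d\Big(\frac{\mathcal E_h^2}{R^2}+\rho\,\mathcal E_h+\rho R^2\Big)
$$

with a constant $C'\ge1$. Take $\eta=1/(4C')$ and $\rho=\eta^2d^2$. Induction on $h$ gives $\mathcal E_h\le\eta dR^2$. Since $|P|\ge dR$, it follows that

$$
\|s^\pm\|\le R^2,\qquad\|\vartheta s^\pm\|\le|P|/4. \tag{15}
$$

### 4.4 Proof of Proposition 3

Let $\Lambda$ be the right side of (12), truncated at order $q_{r-1}^M$. By (15), $\Lambda$ is holomorphic and $|\Lambda|\le CR^2$ on a polydisc $\|q\|\le cd^4$.

Proposition 2 applies to both $\mathcal B_\pm$, after changing $R$ and $d$ by constant factors. So on such a polydisc the function

$$
\mathcal B_+\mathcal B_-e^{-\Lambda}-1
$$

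is holomorphic and bounded by $e^{CR^2}$. By Lemma 4 it is divisible by $q_{r-1}^{M+1}$, and $M+1>R^2$. Shrink the polydisc by a sufficiently large constant factor. The Schwarz lemma then bounds this function by $\frac12$.

Hence $\mathcal B=\mathcal B_+$ has no zeros for $\|q\|\le cd^4$. There $\log\mathcal B$ is holomorphic, vanishes at the origin, and has real part at most $CR^2$. The Borel–Carathéodory inequality on complex lines through the origin gives $|W_n|\le2CR^2(\|q\|/cd^4)^n$. This proves the proposition. ∎

## 5 $q$-expansion near the real axis

We return to the momenta (3), with parameters as in the Theorem. Each $W_n$ is now a rational function of $t$. Put

$$
\delta(t)=\prod_{k=1}^{r-1}|\sin\arg(A_kt)|.
$$

For $|t|\ge1$, conditions (9) hold with $R=C|t|$ and $d=c\,\delta(t)$. Therefore

$$
|W_n(t)|\le|t|^2\Big(\frac{C\|q\|}{\delta(t)^4}\Big)^n. \tag{16}
$$

This bound degenerates in the directions of the poles, but its logarithm is integrable there. For real $a$, the mean of $\log|a+\frac12\sin\theta|$ over $\theta$ is at least $-\log4$. Consequently, for every $t_0\ne0$,

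$$
\frac1{2\pi}\int_0^{2\pi}\log\frac1{\delta\big(t_0+\frac12|t_0|e^{i\theta}\big)}\,d\theta\le(r-1)\log6. \tag{17}
$$

We also need the pole structure that underlies Zamolodchikov's recursion [23].

**Lemma 5.** *Every coefficient of $\mathcal B$ of degree at most $n$ becomes a polynomial in the momenta after multiplication by*
$$\prod_{k=1}^{r-1}\prod_{mm'\le n}\big(P_k^2-(m-\beta m')^2\big).$$

*Proof.* The only denominators come from one inverse Gram matrix for each $k$. At level $\ell$, Kac's determinant [24] is a non-zero constant times
$$\prod_{mm'\le\ell}(\Delta-\Delta_{mm'})^{\mathsf p(\ell-mm')},$$
where $\Delta_{mm'}=\Delta(m-\beta m')$ and $\mathsf p$ counts partitions.

For irrational $\beta$ these zeros are distinct. At $\Delta_{mm'}$ there is a singular vector of level $mm'$, whose descendants give a kernel of dimension at least $\mathsf p(\ell-mm')$. This equals the order of vanishing of the determinant, so the Smith normal form shows that the inverse matrix has a simple pole.

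The resulting divisibility by a monic polynomial in $\Delta$ is an identity between Laurent polynomials in $\beta$. It therefore holds for every $\beta>0$. ∎

### 5.1 Large $t$ at fixed order

By Lemma 5, the poles of $W_n$ satisfy $|t|\le C_0n$. Put $C_1=2C_0+2$. If $|t|\ge C_1n$, then $W_n$ is holomorphic on the disc of radius $|t|/2$ about $t$. Subharmonicity of $\log|W_n|$, together with (16) and (17), gives

$$
|W_n(t)|\le|t|^2(C\|q\|)^n\qquad(|t|\ge C_1n). \tag{18}
$$

This holds for complex $A_k$.

### 5.2 All orders at fixed $t$

The same argument cannot be applied to $W_n$ when $n\gg|t|$, because the logarithm has poles of high multiplicity. We apply it instead to $\mathcal B$ divided by the exponential of its low-order free energy. This ratio has only the poles allowed by Lemma 5.

**Proposition 6.** *Let $A_1,\dots,A_{r-1}$ be real. If $|\mathrm{Im}\,t|\ge1$, or if $t$ is non-resonant and $|t|\ge T_0$, then*

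$$
\boxed{\ |W_n(t)|\le|t|^2(C\|q\|)^n\quad\text{for all }n\ge1\ } \tag{19}
$$

*Proof.* All Kac points are real, so every $t$ with $|\mathrm{Im}\,t|\ge1$ is non-resonant. If also $|t|\le T_0$, then (16) suffices. It remains to treat a non-resonant point $t_0$ with $T=|t_0|$ large.

Let $\mathbb D$ be the disc $|t-t_0|\le T/2$, and put $n_0=\lfloor T/2C_1\rfloor$. Define

$$
U=\mathcal B\,\exp\Big(-\sum_{n\le n_0}W_n\Big)=\exp\Big(\sum_{n>n_0}W_n\Big)=1+\sum_{n>n_0}U_n,
$$

with $U_n$ homogeneous of degree $n$ in $q$. For $n\le n_0$, the functions $W_n$ are holomorphic on $\mathbb D$ and obey (18). By Lemma 5, the poles of $U_n$ in $\mathbb D$ are therefore among the Kac points of level at most $n$, counted once for each label $(k,\pm,m,m')$.

Take a non-real $t\in\partial\mathbb D$ and $\|q\|\le\delta(t)^4/2C$, with $C$ as in (16). Then
$$\sum_{n>n_0}|W_n|\le\tfrac94T^2\,2^{-n_0}\le1$$
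for large $T$. So $|U|\le e$ on this polydisc, and Cauchy's estimate gives $|U_n(t)|\le e\,\big(2C\|q\|/\delta(t)^4\big)^n$.

Fix $q$ with $\|q\|=1$. The Poisson–Jensen formula and (17) give

$$
\log|U_n(t_0)|\le Cn+\sum_{\tau\in\mathbb D,\ mm'\le n}\log\frac{T}{2|\tau-t_0|}. \tag{20}
$$

We claim that the last sum is at most $Cn$. For $\tau\in\mathbb D$ and large $T$, we have $cT\le|m-\beta m'|\le CT$. Put $\ell=\min(m,m')$ and $\ell'=\max(m,m')$. Then

$$
cT\le\ell'\le C(T+\ell),\qquad \ell\le\ell_0:=\min\big(\sqrt n,\ Cn/T\big).
$$

Fix $k$, the sign, the value of $\ell$, and which of $m,m'$ equals $\ell$. The corresponding points belong to an arithmetic progression with step at least $c$. Consider first the nearest one on each side of $\mathrm{Re}\,t_0$. By non-resonance, each contributes at most $\log T+\ell'\le C(T+\ell)$. All the others together contribute at most
$$2\sum_{j\ge1}\log^+\frac T{cj}\le CT.$$
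Summing over the progressions gives $C\ell_0(T+\ell_0)\le Cn$, as claimed.

Thus $|U_n(t_0)|\le(C\|q\|)^n$. On a polydisc $\|q\|\le c$ independent of $t_0$, the series $U$ converges and $|U-1|\le\frac12$. On this polydisc
$$\log\mathcal B=\sum_{n\le n_0}W_n+\log U$$
is holomorphic and bounded by $CT^2$. Cauchy's estimate gives (19). ∎

## 6 Genus expansion. Comparison

**Identification of the prepotentials.** By (18), $\hbar^2W_n$ is holomorphic for $|\hbar|\le1/C_1n$, jointly with the parameters. Hence

$$
\hbar^2W_n=\sum_{h\ge0}w_{n,h}\,\hbar^h,\qquad|w_{n,h}|\le(C\|q\|)^n(C_1n)^h. \tag{21}
$$

By Lemma 5, the $w_{n,h}$ are polynomials in $q$, $\alpha_i$, $S_a$ and $A_1^{-1},\dots,A_{r-1}^{-1}$.

Take $\alpha_i>0$, expand (21) at $S=0$, and substitute $S_a=\hbar N_a$. This gives the expansion of $\hbar^2W_n$ at fixed $N_a$, and each of its coefficients is a polynomial in the $N_a$.

The coefficients of the left side of (2) are also polynomials in the $N_a$, because the Gaussian correlators are (see the recursion in [7, section 3]). By Proposition 1 and (8), the two sets of polynomials agree at all non-negative integers. They are therefore equal, and

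$$
F_{h/2}=\sum_{n\ge1}w_{n,h}. \tag{22}
$$

Together with Proposition 1, this proves the first two assertions of the Theorem.

**Proof of (a).** Choose $\rho_0$ with $C\rho_0\le1/e$. Then (21) and (22) give

$$
|F_{h/2}|\le C_1^h\sum_{n\ge1}e^{-n}n^h\le C^{h+1}h!\,.
$$

**Proof of (b).** Put $g_n(t)=t^{-2}W_n(t)$. Let $\Gamma_n$ be the positively oriented boundary of the rectangle $|\mathrm{Re}\,t|\le C_1n$, $|\mathrm{Im}\,t|\le1$. It encloses all poles of $g_n$. By (18) and (19), $|g_n|\le(C\|q\|)^n$ on $\Gamma_n$.

The Borel transform of $g_n-w_{n,0}$ is

$$
\widehat g_n(\xi)=\sum_{h\ge1}w_{n,h}\frac{\xi^{h-1}}{(h-1)!}=\frac1{2\pi i}\oint_{\Gamma_n}e^{t'\xi}g_n(t')\,dt'.
$$

Absorbing the length of $\Gamma_n$ into the constant, we get

$$
|\widehat g_n(\xi)|\le(C\|q\|)^n\,e^{C_1n|\mathrm{Re}\,\xi|+|\mathrm{Im}\,\xi|}. \tag{23}
$$

Decrease $\rho_0$ so that $C\rho_0\le1/e$ for this $C$ as well. Then $\sum_n\widehat g_n$ converges in the strip $|\mathrm{Re}\,\xi|<C_1^{-1}\log(\rho_0/\|q\|)$, and its sum is bounded by $e^{|\mathrm{Im}\,\xi|}$. By (22), the sum is $\widehat F$.

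For $\pm\,\mathrm{Im}\,t>1$, Fubini's theorem and Cauchy's formula give

$$
\int_0^{\mp i\infty}e^{-t\xi}\,\widehat g_n(\xi)\,d\xi=\frac1{2\pi i}\oint_{\Gamma_n}\frac{g_n(t')\,dt'}{t-t'}=g_n(t)-w_{n,0}.
$$

The bound (23) allows us to sum over $n$ under the integral, which gives (5). By (19), $\sum_nW_n$ converges, so $\mathcal B=\exp\sum_nW_n$ converges and has no zeros.

**Proof of (c).** Convergence and absence of zeros again follow from (19). We claim that

$$
\Big|g_n(t)-\sum_{h<H}w_{n,h}t^{-h}\Big|\le(H+2)\,(C\|q\|)^n\Big(\frac{2C_1n}{|t|}\Big)^H.
$$

If $|t|\ge2C_1n$, this follows by summing the geometric tail in (21). If $|t|<2C_1n$, we bound each of the $H+1$ terms separately by (19) or (21). Summing over $n$ as in (a) gives (6).

Finally, an excluded interval can meet $|t|\ge T$ only if $\max(m,m')\ge cT-C$. There are $O(\ell')$ labels with $\max(m,m')=\ell'$, and each excludes an interval of length $2e^{-\ell'}$. The total length is at most $Ce^{-T/C}$. This completes the proof of the Theorem. ∎

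## 7 Conclusion

We have compared the two treatments of the multi-Penner ensemble at finite $\hbar$ and finite $q$.

• On the quasiclassical side, the prepotentials of all genera are holomorphic on one domain. For $\alpha_i>0$, their double series in $S$ and $q$ converge on a polydisc independent of the genus.

• On the conformal side, the block has no zeros in a fixed polydisc for all large non-resonant $t$, when the internal $A_k$ are real. Truncating (6) at $H\approx|t|/C$ recovers its logarithm with an exponentially small error, also for real $\hbar$.

• The two sides are related by the exact formula (5), with no additional non-perturbative term:

$$
\boxed{\ \log\mathcal B=\text{Borel sum of }\sum_{g}\hbar^{2g-2}F_g\ \text{ along the imaginary axis}\ }
$$

By the AGT formula (24) below, the same statement holds for the Nekrasov function of the linear $U(2)$ quiver at any real negative ratio $\epsilon_2/\epsilon_1=-\beta$, once its elementary $U(1)$ factor is removed.

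The Theorem is restricted to small moduli, and parts (b) and (c) to real internal $A_k$. It shows that the strip is free of Borel singularities, but it does not locate the singularities outside the strip. The Stokes constants conjectured in [18] are therefore not addressed here.

## 8 Appendix. A uniform bound on the Nekrasov sum

We prove Proposition 2. For Young diagrams $\lambda,\mu$, with arm and leg lengths $\mathsf a$ and $\mathsf l$, put

$$
\mathsf N_{\lambda\mu}(z)=\prod_{s\in\lambda}\big(z-\mathsf l_\mu(s)-\beta(\mathsf a_\lambda(s)+1)\big)\prod_{s\in\mu}\big(z+\mathsf l_\lambda(s)+1+\beta\,\mathsf a_\mu(s)\big).
$$

Thus $\mathsf N_{\lambda\mu}(z)=\prod(z+w)$, where $w$ runs over $|\lambda|+|\mu|$ real numbers that we call weights.

Put $\epsilon=1-\beta$. In our normalization, the AGT formula proved by Alba, Fateev, Litvinov and Tarnopolsky [25] reads

$$
\mathcal B\prod_{2\le i<j\le r+1}\Big(1-\frac{x_i}{x_j}\Big)^{\frac{(p_i-\epsilon)(p_j+\epsilon)}{2\beta}}
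=\sum_{\lambda}\prod_{k=1}^{r-1}q_k^{|\lambda^k_+|+|\lambda^k_-|}\;
\frac{\prod_{k=0}^{r-1}\prod_{a,b=\pm}\mathsf N_{\lambda^k_a\lambda^{k+1}_b}\Big(\frac{aP_k-bP_{k+1}+p_{k+2}-\epsilon}2\Big)}{\prod_{k=1}^{r-1}\prod_{a,b=\pm}\mathsf N_{\lambda^k_a\lambda^k_b}\Big(\frac{(a-b)P_k}2\Big)}. \tag{24}
$$

The sum is over pairs of diagrams $(\lambda^k_+,\lambda^k_-)$ for $1\le k\le r-1$, and $\lambda^0_\pm=\lambda^r_\pm=\varnothing$. For $\|q\|\le\frac12$, the product on the left has modulus between $e^{-CR^2}$ and $e^{CR^2}$. So it suffices to bound the sum. Let $n$ be the total number of boxes in a term.

### 8.1 Pairs of diagrams

Put $\kappa=1/\big((1+\beta)R\big)$ and

$$
\varphi(w)=\int_0^\kappa(1-\cos\omega w)\frac{d\omega}\omega=\log\Big(1+\frac{|w|}R\Big)+O(1).
$$

Let $\Phi_{\lambda\mu}$ be the sum of $\varphi$ over the weights of $\mathsf N_{\lambda\mu}$. We claim that

$$
|\Phi_{\lambda\mu}-\Phi_{\lambda\varnothing}-\Phi_{\varnothing\mu}|\le C(|\lambda|+|\mu|). \tag{25}
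$$

Put $t_1=e^{i\omega}$, $t_2=e^{-i\beta\omega}$ and $\chi_\lambda=\sum_{(a,b)\in\lambda}t_1^{a-1}t_2^{b-1}$, where $a$ labels rows. The standard character formula [26, Theorem 2.11] is

$$
\sum_we^{i\omega w}=t_1t_2\chi_\lambda+\overline{\chi_\mu}-(1-t_1)(1-t_2)\chi_\lambda\overline{\chi_\mu}.
$$

The left side of (25) is therefore at most $\frac\beta2\int_0^\kappa\omega\big(|\chi_\lambda|^2+|\chi_\mu|^2\big)d\omega$.

To estimate this integral we use the profile of the diagram, as in [27]. Regard $\lambda$ as a union of unit squares in the positive quadrant. Let $\varrho(w)$ be the length of the set $\{v:(w+\beta v,v)\in\lambda\}$. Then $\varrho\ge0$ and $\int\varrho=|\lambda|$.

This set is an interval. Its lower endpoint lies on the axes and its upper endpoint on the outer boundary of the diagram. Along either curve $|\Delta v|\le|\Delta w|/\beta$, so $\varrho$ is Lipschitz with constant $L=2/\beta$.

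The Fourier transform $\widehat\varrho$ is $\chi_\lambda$ times the Fourier transform of one square. The latter has modulus at least $\frac12$ for $0\le\omega\le\kappa$. By Plancherel's theorem,

$$
\int_0^\kappa\omega|\chi_\lambda|^2d\omega\le C\iint\frac{(\varrho(w)-\varrho(w'))^2}{(w-w')^2}\,dw\,dw'\le2C\iint\min\Big(L^2,\frac{\varrho(w)^2}{(w-w')^2}\Big)dw'\,dw=8CL|\lambda|.
$$

In the middle step we used symmetry to restrict to $\varrho(w')\le\varrho(w)$. This proves (25).

In the numerator of (24), every diagram occurs twice as a first index and twice as a second index. The same is true in the denominator. Hence (25) gives

$$
\prod_{\text{numerator}}(R+|w|)\le C^n\prod_{\text{denominator}}(R+|w|). \tag{26}
$$

### 8.2 The denominators

By (9), every numerator factor has modulus at most $C(R+|w|)$. There are $2n$ denominator factors with $a\ne b$, and each satisfies $|{\pm P_k}+w|\ge d(R+|w|)/3$.

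For $a=b$, each box $s$ gives two factors, both of modulus at least $\min(1,\beta)\,\mathsf h(s)$, where $\mathsf h$ is the hook length. By (26), the coefficient of a term of (24) is at most

$$
\Big(\frac C{d^2}\Big)^n\prod_{k,a}\ \prod_{s\in\lambda_a^k}\Big(1+\frac{CR}{\mathsf h(s)}\Big)^2.
$$

Boxes of equal hook length lie in distinct rows and distinct columns; a count of this kind is also used in [10, Lemma 2.3]. Every box lies in a row or column that meets the Durfee square. So each hook length occurs at most $2\sqrt{|\lambda|}$ times, and

$$
\sum_{s\in\lambda}\log\Big(1+\frac{CR}{\mathsf h(s)}\Big)\le C|\lambda|+2\sqrt{|\lambda|}\sum_{1\le\mathsf h\le R}\log\Big(1+\frac{CR}{\mathsf h}\Big)\le C\big(|\lambda|+R^2\big).
$$

Each term of (24) is thus bounded by $e^{CR^2}(C\|q\|/d^2)^n$. There are at most $C^n$ terms with $n$ boxes. Summing over $n$ proves Proposition 2. ∎
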